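\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\ten}{\mathscr T}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\cl}{\mathfrak c}
\newcommand{\err}{\mathfrak e}
\newcommand{\TV}{\mathrm{TV}}

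\title[Mixing for the stochastic Ericksen--Leslie equation]
{Coercivity and exponential mixing for the stochastic Ericksen--Leslie
equation with an unstable target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of the liquid crystal flow on the
two-dimensional torus when a coloured noise acts on the order parameter alone.
The order parameter takes values in a homogeneous space without stable entire
harmonic maps, such as $\mathbb S^n$ with $n\ge3$ or the biaxial space
$SO(3)/D_2$. The energy law of this system is not coercive, since there are
equilibria of arbitrarily large energy. We show that the noise restores
coercivity. We deduce that each homotopy class carries exactly one invariant
measure, which attracts every solution in the class exponentially fast in total
variation. There is no restriction on the size of the data or of the noise.
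\end{abstract}

\maketitle
{\small\textit{Mathematics Subject Classification ---} 60H15, 37A25, 76A15, 58E20}
\tableofcontents

\section{Introduction}
\subsection{Motivations}
Let $\T^2=\R^2/\mathbb Z^2$, and let $N\subset\R^d$ be an orbit of a compact
connected group $G\subset SO(d)$ with Lie algebra $\g$. In the simplified
Ericksen--Leslie theory, a liquid crystal is described by a velocity $v$ with
values in $\R^2$ and an order parameter $u$ with values in $N$. When the
molecules undergo random rotations, the equations are
\begin{equation}\label{SEL}\tag{SEL}
\left\{\begin{aligned}
&\d v=\big(\Delta v-v\cdot\nabla v-\div(\nabla u\odot\nabla u)-\nabla\pi\big)\d t,
\qquad\div v=0,\\
&\d u=\big(\ten_u-v\cdot\nabla u+b(x,u)\big)\d t+(\circ\d W)\,u .
\end{aligned}\right.
\end{equation}
Here $(\nabla u\odot\nabla u)_{ij}=\partial_iu\cdot\partial_ju$, the tension
$\ten_u$ is the tangential part of $\Delta u$, and $W(t,x)$ is a $\g$-valued
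Wiener process. The term $b(x,u)\in T_uN$ is an arbitrary smooth torque, due for
instance to an applied field or a bulk potential. Deleting $v$ and $b$ gives the
stochastic harmonic map flow.

Without noise, the theory follows Struwe's work \cite{St} on the harmonic map
flow. Global solutions with finitely many singular times were obtained in
\cite{LLW,Ho} for $N=\mathbb S^2$. Biaxial models and general targets are
studied in \cite{LiLW,DHW}. Singularities do form on planar domains
\cite{CDY,LLWWZ}, and these examples are also solutions with values in any
$\mathbb S^n$, $n\ge2$.

For $N=\mathbb S^2$, stochastic counterparts of Struwe's solutions were
constructed by Hocquet \cite{H1} without fluid, and by de Bouard, Hocquet and
Prohl \cite{DHP} for \eqref{SEL}. See \cite{DW,FGH} for later existence results,
and \cite{H2} for blow-up under a corotational noise. These works concern
bounded time intervals. The question that motivates \cite{DHP}, however, is
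which textures withstand thermal fluctuations, and this is a question about
large times. Invariant measures are known for finite spin systems \cite{NP} and
for the Landau--Lifshitz--Gilbert equation on an interval \cite{Gu}. We are not
aware of an ergodic theorem for \eqref{SEL}, or for the stochastic harmonic map
flow into a sphere, in two dimensions.

The first obstacle is the energy law. Set
\[
E=\tfrac12\|v\|_{L^2}^2+\tfrac12\|\nabla u\|_{L^2}^2,\qquad
\D=\|\nabla v\|_{L^2}^2+\|\ten_u\|_{L^2}^2 .
\]
The noise supplies energy at a bounded rate, and the flow removes it at the rate
$\D$. For the Navier--Stokes equations, the Poincar\'e inequality gives
$\D\ge cE$, and ergodic theory starts from there. Here $\D$ vanishes whenever
$v=0$ and $u$ is harmonic, and such states have arbitrarily large energy. So the
energy law does not prevent $E$ from growing linearly forever. There are two
further obstacles. An energy bound gives no control of the regularity, because
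$E$ is scale invariant, and the noise does not act on the velocity.

In this work we overcome these obstacles for a class of targets containing the
spherical space forms of dimension at least three. The main point is an estimate
which has no deterministic analogue: on average, $\D$ controls the
\emph{supremum} norm of $(v,\nabla u)$, with a constant independent of the
energy. It leads to a complete answer to the above question for these targets.
The homotopy class of the texture is kept forever, and all other information
about the initial state is lost exponentially fast.

\medskip
\textbf{Organization of the paper.}
The results are stated in Section \ref{sec:main}, and the method is outlined in
Section \ref{sec:strategy}. Section \ref{sec:local} contains the local theory.
Section \ref{sec:escape} gives a lower bound for the dissipation at one scale,
and Section \ref{sec:apriori} turns it into a priori estimates. Mixing is proved
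in Section \ref{sec:mixing}. One computation is deferred to Appendix \ref{app}.

\subsection{Notation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar
product of $L^2$, and $\mathscr P$ for the Leray projection. Repeated indices
are summed. The state space is the Polish space
\[
\X=\Big\{y=(v,u)\in C^0(\T^2;\R^2)\times C^1(\T^2;N):\
\div v=0,\ \textstyle\int v=0\Big\}.
\]
For a homotopy class $\cl$ of maps $\T^2\to N$, the set
$\X_\cl=\{y\in\X:u\in\cl\}$ is open and closed. We let
\[
m(y)=\sup_x\big(|v(x)|^2+|\nabla u(x)|^2\big)^{1/2},
\qquad\text{so that }2E\le m^2 .
\]
For probability measures, $\|\nu-\nu'\|_\TV=\sup_A|\nu(A)-\nu'(A)|$.

Let $\Pi(u)$ be the orthogonal projection onto $T_uN$. Then
$\ten_u=\Pi(u)\Delta u=\Delta u+A(u)(\partial_ju,\partial_ju)$, where $A$ is the
second fundamental form, up to sign. For a field $\xi$ tangent to $N$ along $u$,
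the index form and the Jacobi operator are given by
\[
Q_u(\xi)=\langle\J_u\xi,\xi\rangle
=\int|\Pi(u)\nabla\xi|^2-R^N(\xi,\partial_ju)\partial_ju\cdot\xi .
\]
We use them also when $u$ is not harmonic. The normal part of $\nabla\xi$ is
algebraic in $\xi$. Hence, for a smooth symmetric matrix $V=V(u,\nabla u)$,
\begin{equation}\label{Q}
Q_u(\xi)=\|\nabla\xi\|^2-\langle V\xi,\xi\rangle,\qquad
\J_u\xi=-\Pi(u)(\Delta\xi+V\xi).
\end{equation}

\subsection{Assumptions on the noise and the target, and main results}\label{sec:main}

\begin{assumption}\label{ass:W}
We have $W(t,x)=\sum_l\mathbf B_l(t)\,\psi f_l(x)$, where $(f_l)$ is an
orthonormal basis of $L^2(\T^2)$ and the $\mathbf B_l$ are independent standard
Brownian motions in $\g$. The operator $\psi:L^2\to H^8$ is Hilbert--Schmidt,
and its range contains $H^r$ for some integer $r\ge10$.
\end{assumption}

An example is $\psi=\varsigma(1-\Delta)^{-r/2}$, with any $\varsigma>0$. By the
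closed graph theorem, the Cameron--Martin norm of a path $\int_0^\cdot H\d t$ is
at most $C\|H\|_{L^2_tH^r_x}$.

\begin{assumption}\label{ass:N}
For every nonconstant harmonic map $\omega:\R^2\to N$ with bounded gradient,
there is a smooth compactly supported tangent field $\xi$ with
$Q_\omega(\xi)<0$. Moreover $\dim N\ge3$, and $N$ is orientable if $\dim N=3$.
\end{assumption}

This holds whenever $N$ has constant positive curvature and $\dim N\ge3$ (Lemma
\ref{lem:sphere}). The following cases are of physical interest.
\begin{itemize}
\item The spheres $\mathbb S^n$, $n\ge3$. In particular $\mathbb S^4$ is the
space of $Q$-tensors of a nematic under the Lyuksyutov constraint \cite{DMP},
with $b$ given by the bulk potential.
\item The space $SO(3)$ of orthonormal frames $(n_1,n_2,n_3)$.
\item The biaxial space $SO(3)/D_2$, embedded by $(n_i\otimes n_i)_{i\le3}$.
\end{itemize}

A \emph{solution} on $[0,\tau)$ is an adapted process with paths in
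$C([0,\tau);\X)\cap C((0,\tau);C^2\times C^3)$ which satisfies \eqref{SEL} at
every point $x$. We denote by $P_t(y,\cdot)$ the law at time $t$ of the solution
starting from $y$.

\begin{theorem}[Exponential mixing]\label{thm:mix}
Let Assumptions \ref{ass:W} and \ref{ass:N} hold. For every $y\in\X$, equation
\eqref{SEL} has a unique solution on $[0,\infty)$. Each set $\X_\cl$ carries
exactly one invariant probability measure $\nu_\cl$, and there are
$\alpha,c,C>0$ such that
\[
\|P_t(y,\cdot)-\nu_\cl\|_\TV\le Ce^{\alpha E(y)-ct}
\qquad\text{for all }y\in\X_\cl,\ t\ge0 .
\]
Furthermore, $\int(e^{\alpha E}+m^p)\d\nu_\cl<\infty$ for every $p\in(0,2)$.
\end{theorem}

Thus there is exactly one ergodic measure for $\mathbb S^n$, there are $4$ for
$SO(3)$, and there are $22$ for $SO(3)/D_2$. These are the numbers of conjugacy
classes of commuting pairs in $\pi_1(N)$. The theorem rests on the following
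substitute for the Poincar\'e inequality.

\begin{theorem}[Coercivity]\label{thm:coer}
Let Assumptions \ref{ass:W} and \ref{ass:N} hold, and let $p\in(0,2)$. There is
$C_p$ such that, for every initial datum and every bounded stopping time
$\sigma$,
\begin{equation}\label{coer}
\E\int_0^\sigma m^p\d t\le C_p\,\E\Big[1+\sigma+\int_0^\sigma\D\d t\Big].
\end{equation}
\end{theorem}

\begin{remark}
Inequality \eqref{coer} is false when $\psi=0$ and $b=0$. Indeed, take $v=0$ and
let $u=u(x_1)$ run many times around a closed geodesic.
\end{remark}

\begin{remark}
Both theorems also hold for the stochastic harmonic map flow. It suffices to
delete the fluid variables from the proofs, and to take $\mathcal S=0$ in
Section \ref{sec:coupling}.
\end{remark}

\begin{remark}
The target $\mathbb S^2$ of \cite{DHP} is \emph{not} covered. Rational maps are
stable, so Assumption \ref{ass:N} fails, and we make no claim about that case.
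\end{remark}

\subsection{Strategy of the proof}\label{sec:strategy}

\emph{Step 1: dissipation at one scale.}
Suppose that $m\approx1/\lambda$ is large. A solution which dissipates little is
close, at scale $\lambda$, to an entire harmonic map, and that map is unstable.
We shift the noise by a power of $\lambda$ in an unstable direction, which
hardly changes its law. The original and the shifted solution cannot both
dissipate little during a time of order $\lambda^2|\log\lambda|$. This use of
two trajectories comes from the study of perturbed gradient descent near saddle
points \cite{JGN}. With the fluid, the linearized system is not self-adjoint,
and at large energy we have no spectral gap. We therefore use a functional from
the energy principle for dissipative systems \cite{Ba}, and let its growth rate
vary in time in order to absorb the errors.

\emph{Step 2: a priori estimates.}
No constant in Step 1 depends on the energy. Summing over successive stopping
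times gives \eqref{coer}, and also shows that solutions do not explode. It
follows that $e^{\alpha E}$ is a Lyapunov function.

\emph{Step 3: coupling.}
Near a suitable immersion $u_*$, the linearized elastic force can produce any
force on the fluid. This allows us to make two solutions \emph{equal} in finite
time, by a feedback acting on the order parameter only. The feedback involves
more and more frequencies, as in \cite{LR,Xi}. Differences are measured in
$H^{-1}\times L^2$, as in the uniqueness proof of \cite{DHP}. Harris' theorem
then gives the result.

\section{Local solvability}\label{sec:local}

\subsection{A pathwise formulation}
We remove the stochastic integral by a Doss--Sussmann transformation (compare
\cite{GLT}). Since $H^8$ is an algebra, the linear equation
$\d g=(\circ\d W)g$, $g(0)=I$, has bounded coefficients in $H^8$. Its solution
takes values in $G$, and the Burkholder inequality gives
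\begin{equation}\label{theta}
\E\,\theta(t)^2\le Ct\quad(t\le1),\qquad\text{where }
\theta(t):=\sup_{s\le t}\|g(s)-I\|_{H^8(\T^2)} .
\end{equation}
We shall also replace $W$ by $W+\int_0^\cdot H\d t$, where $H$ is a $\g$-valued
\emph{control}. This adds the drift $Hu$ to \eqref{SEL}. Keep the same $g$, and
put $u=gz$ and $a_j=g^{-1}\partial_jg$. By the product rule, the equation is
equivalent to
\begin{equation}\label{PDE}
\left\{\begin{aligned}
&\partial_tv=\Delta v-\mathscr P\div(v\otimes v+\nabla z\odot\nabla z+R_2),\\
&\partial_tz+v\cdot\nabla z=\ten_z+R_1+F,
\end{aligned}\right.
\end{equation}
where $F=g^{-1}Hgz$ and
\begin{align*}
R_1&=\Pi(z)\big[2a_j\partial_jz+(\partial_ja_j+a_ja_j)z\big]-v^ja_jz+g^{-1}b(x,gz),\\
(R_2)_{ij}&=\partial_iz\cdot a_jz+a_iz\cdot\partial_jz+a_iz\cdot a_jz .
\end{align*}
The first term of $R_1$ equals $g^{-1}\ten_u-\ten_z$. Recall also that
$\mathscr P\div(\nabla z\odot\nabla z)=\mathscr P((\nabla z)^T\ten_z)$. We write
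$Y=(v,\nabla z)$.

For $\lambda\in(0,1]$, working \emph{at scale $\lambda$} means replacing
$(v,u,z,g,H,b)$ by
\[
(\lambda v,\,u,\,z,\,g,\,\lambda^2H,\,\lambda^2b)(\lambda^2t,\lambda x),
\qquad x\in\T_\lambda:=\R^2/\lambda^{-1}\mathbb Z^2 .
\]
The system \eqref{PDE} and the integral $\int\D\d t$ are unchanged, and $m$ is
multiplied by $\lambda$. The quantity $\theta$ always refers to the original
variables. As long as $\theta\le1$, we have at scale $\lambda$
\begin{equation}\label{a}
\|a\|_{C^5(\T_\lambda)}\le C\lambda\theta,\qquad\|a\|_{H^5(\T_\lambda)}\le C\theta .
\end{equation}
The Sobolev inequalities, and Ladyzhenskaya's inequality
$\|f\|_{L^4}^2\le C\|f\|\|f\|_{H^1}$, hold on $\T_\lambda$ with constants
independent of $\lambda$.

\begin{lemma}\label{lem:local}
Let $y\in\X$, let $g$ be a continuous path in $H^8(\T^2;G)$ with $g(0)=I$, and
let $H\in L^\infty_tH^r_x$. Then \eqref{PDE} has a unique maximal solution,
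which depends continuously on $(y,g)$. If its lifetime $\tau$ is finite, then
$m$ is unbounded on $[0,\tau)$.

Work at scale $\lambda$, and suppose that $\theta\le1$ and
$\|H\|_{H^r(\T_\lambda)}\le1$. Then, with constants independent of $\lambda$:
\begin{enumerate}
\item[(a)] if $\|Y(0)\|_\infty\le M$, then
$\|(v,z)(t)-e^{t\Delta}(v,z)(0)\|_{C^0\times C^1}\le C_M\sqrt t$ for $t\le t_M$;
\item[(b)] if $\|Y\|_\infty\le M$ on $[0,t]$, then $\|Y(t)\|_{C^4}$ is bounded
by $C_M(1+t^{-2})$, and also by a constant depending only on $M$ and
$\|Y(0)\|_{C^4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual theory of bounded mild solutions. On $\R^2$, the kernels of
$\nabla e^{t\Delta}$ and $e^{t\Delta}\mathscr P\div$ have $L^1$ norm
$Ct^{-1/2}$. The resulting $L^\infty$ bounds therefore hold on every
$\T_\lambda$. The nonlinearities are polynomials of degree two in $Y$, with
coefficients which are $C^4$ in $(x,z)$, uniformly in $\lambda$ by \eqref{a}. We
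extend them off $N$ through the nearest point projection, as for the harmonic
map flow, so that the constraint is preserved. Duhamel's formula is then a
contraction in $C_t(C^0\times C^1)$ on a time interval depending on $M$. This
gives the first assertions and (a). For $k\le4$, the $C^k$ norm of the
nonlinearities is at most $C_M(1+\|Y\|_{C^k})$. So (b) follows from Duhamel's
formula and the singular Gronwall lemma, gaining one derivative at a time.
\end{proof}

Hence \eqref{SEL} has a unique maximal solution. It is a measurable function of
the datum and the noise, and uniqueness yields the strong Markov property.

\subsection{The energy law}
For $B\in\g$ and a scalar function $\phi$, the Dirichlet energy of
$e^{s\phi B}u$ equals $\frac12\|\nabla u+s\nabla\phi\,Bu\|^2$. The It\^o
correction for $E$ is therefore bounded by a constant. The transport and elastic
terms cancel, as in \cite{DHP}, and $|\langle\ten_u,b\rangle|\le\frac12\D+C$.
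Thus, for $t<\tau$,
\begin{equation}\label{energy}
\Big|E(t)-E(0)+\int_0^t\D\d s-M_t\Big|\le\frac12\int_0^t\D\d s+c_0t,
\qquad\langle M\rangle_t\le c_0\int_0^t\D\d s,
\end{equation}
where $M_t=-\int_0^t\langle\ten_u,(\mathrm dW)u\rangle$ is a local martingale.
By localization and Fatou's lemma,
\begin{equation}\label{diss}
\E\int_0^{T\wedge\tau}\D\d t\le2E(0)+2c_0T .
\end{equation}

\section{Dissipation at one scale}\label{sec:escape}

Throughout this section we work at scale $\lambda$.

\begin{proposition}\label{prop:escape}
For every $C_0$ there are $K\ge1$ and $\kappa,\lambda_0\in(0,1)$ with the
following property. Let $\lambda\le\lambda_0$, and suppose that the initial
datum satisfies
\begin{equation}\label{datum}
\tfrac12\le m(0)\le2,\qquad\|(v_0,\nabla u_0)\|_{C^4(\T_\lambda)}\le C_0 .
\end{equation}
Put $\ell=K\log(1/\lambda)$ and $\sigma=\ell\wedge\inf\{t:m(t)\ge4\}$. Then
\[
\P\Big(\int_0^\sigma\D\d t>\frac\kappa\ell\Big)\ge\frac13 .
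\]
\end{proposition}

Note that the energy of such a datum may be of order $\lambda^{-2}$.

\subsection{Unstable directions}
The first lemma is a localized form of Leung's averaging argument \cite{Le}.

\begin{lemma}\label{lem:sphere}
Assumption \ref{ass:N} holds if $N$ has constant positive curvature and
dimension $n\ge3$.
\end{lemma}

\begin{proof}
Spherical space forms of odd dimension are orientable. After lifting $\omega$
and rescaling the metric, we may assume that $N=\mathbb S^n\subset\R^{n+1}$, so
that $V=|\nabla\omega|^2$. For $\varphi\in C_c^\infty(\R^2)$ and an orthonormal
basis $(e_i)$ of $\R^{n+1}$,
\[
\sum_iQ_\omega\big(\varphi\,\Pi(\omega)e_i\big)
=n\int|\nabla\varphi|^2-(n-2)\int|\nabla\omega|^2\varphi^2 .
\]
In the plane, we can take $\varphi=1$ on any given disc and make
$\int|\nabla\varphi|^2$ arbitrarily small. The sum is then negative.
\end{proof}

\begin{lemma}\label{lem:dir}
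There is $\mu=\mu(C_0)\in(0,\frac14]$ such that, for small $\lambda$, each datum
satisfying \eqref{datum} has one of the following properties:
\begin{enumerate}
\item[(i)] $\|v_0\|_\infty+\|\ten_{u_0}\|_\infty\ge\mu$;
\item[(ii)] $Q_{u_0}(hu_0)\le-\mu$ for some $h:\T_\lambda\to\g$ with
$\|h\|_{H^r}\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\mu_k\to0$ and $\lambda_k\to0$, translated
so that $|\nabla u_k(0)|\ge\frac14$. A subsequence converges in
$C^2_{\rm loc}(\R^2)$ to a nonconstant harmonic map $\omega$ with bounded
gradient. Let $\xi$ be given by Assumption \ref{ass:N}. Since $G$ acts
transitively on $N$, we can write $\xi=h\omega$ with
$h\in C_c^\infty(\R^2;\g)$, and we normalize $\|h\|_{H^r}=1$. Then
$Q_{u_k}(hu_k)\to Q_\omega(\xi)<0$, which is a contradiction.
\end{proof}

\subsection{Quiet solutions}
Call a solution \emph{quiet} if $\int_0^\sigma\D\d t\le\kappa/\ell$. The proof
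involves two more small constants $\gamma_0$ and $t_1$. The order of choice is
\[
\mu,\quad\gamma_0,\quad K:=(2r+3)/\gamma_0,\quad t_1,\quad\kappa,\quad\lambda_0 .
\]
Constants denoted by $C$ do not depend on $t_1$, $\kappa$ or $\lambda$.

Let $\Omega_\lambda=\{\theta(\lambda^2\ell)\le\lambda^{1/2}\}$. By
\eqref{theta}, $\P(\Omega_\lambda)\ge1-C\lambda\ell$. We argue pathwise on
$\Omega_\lambda$, and allow a control with $\|H\|_{H^r}\le\lambda$. By Lemma
\ref{lem:local}(b), \eqref{a} and the equation, we have on $[0,\sigma]$
\begin{equation}\label{bounds}
\begin{gathered}
\|Y\|_{C^4}+\|\partial_tY\|_{C^1}+\|\partial_tz\|_\infty\le C,\\
\|R_1\|_{H^4}+\|R_2\|_{H^4}+\|F\|_{H^4}\le C\lambda^{1/2}.
\end{gathered}
\end{equation}
For $\partial_tv$ we used
$\mathscr P\div=e^\Delta\mathscr P\div-\int_0^1e^{t\Delta}\mathscr P\div\Delta\d t$.
In particular $\sigma>t_1$. Set
\[
D_t=\partial_t+v\cdot\nabla,\qquad
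\delta(t)=\|\ten_z(t)\|_{H^3}+\|\nabla v(t)\|_{H^3}+\lambda^{1/2}.
\]

\begin{lemma}\label{lem:quiet}
On $\Omega_\lambda$, a quiet solution satisfies $\sigma=\ell$ and
\begin{gather}
\sqrt\ell\,\sup_{[t_1,\ell]}\delta+\int_{t_1}^\ell\delta\d t\le C_{t_1}\sqrt\kappa,
\label{slow1}\\
|D_tz|+|D_tY|\le C\delta .\label{slow2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the linearization of $z\mapsto\ten_z$, that is,
\[
\mathcal L\phi=\Delta\phi+2A(z)(\partial_j\phi,\partial_jz)
+(A'(z)\phi)(\partial_jz,\partial_jz).
\]
Then $\partial_t\ten_z=\mathcal L(\ten_z+R_1+F)-\mathcal L(v\cdot\nabla z)$.
Since $\mathcal L\partial_jz=\partial_j\ten_z$, we have
\[
\mathcal L(v\cdot\nabla z)=v\cdot\nabla\ten_z+\Delta v^j\partial_jz
+2\partial_iv^j\big(\partial_{ij}z+A(z)(\partial_jz,\partial_iz)\big).
\]
Moreover,
$\partial_t\nabla v=\Delta\nabla v-\nabla\mathscr P(v\cdot\nabla v+(\nabla z)^T\ten_z+\div R_2)$.
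By \eqref{bounds}, the pair $U=(\ten_z,\nabla v)$ therefore satisfies
\[
\|(\partial_t-\Delta)U\|_{H^j}\le C\|U\|_{H^{j+1}}+C\lambda^{1/2},\qquad j=0,1,2 .
\]
Three applications of Duhamel's formula give, for $t_1/2\le t-s\le t_1$,
\[
\|U(t)\|_{H^3}\le C_{t_1}\big(\|U(s)\|+\lambda^{1/2}\big).
\]
Also $\|U(s)\|\le\D(s)^{1/2}+C\lambda^{1/2}$. Averaging over $s$, we find
\[
\delta(t)^2\le C_{t_1}\Big(\int_{t-t_1}^t\D\d s+\lambda\Big),\qquad t_1\le t\le\sigma .
\]
For small $\lambda$ we have $\lambda\ell^2\le\kappa$. So both $\sup\delta^2$ and
$\int\delta^2\d t$ are at most $C_{t_1}\kappa/\ell$ on $[t_1,\sigma]$. By the
Cauchy--Schwarz inequality, \eqref{slow1} holds on this interval.

The equations give $\|D_tz\|_{H^3}+\|D_tv\|_{H^2}\le C\delta$. Since
$D_t\partial_iz=\partial_iD_tz-\partial_iv\cdot\nabla z$, we obtain
\eqref{slow2}. Integrating along the flow of $v$, we get
$\|Y\|_\infty\le2+Ct_1+C_{t_1}\sqrt\kappa\le3$ on $[0,\sigma]$. By \eqref{a},
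$m$ does not reach $4$, and so $\sigma=\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:escape}}
Suppose first that Lemma \ref{lem:dir}(i) holds. Since $v$ has zero mean, its
Fourier series on $\T_\lambda$ gives
$\|v\|_\infty\le C|\log\lambda|^{1/2}\|\nabla v\|_{H^1}$. By \eqref{bounds} and
\eqref{slow1}, a quiet solution would satisfy, on $\Omega_\lambda$,
\[
\mu-Ct_1\le\|v(t_1)\|_\infty+\|\ten_z(t_1)\|_\infty\le C_{t_1}\sqrt\kappa .
\]
This is false by the choice of $t_1$ and $\kappa$, and the proposition follows
in this case.

From now on, let $h$ be given by Lemma \ref{lem:dir}(ii). Let $(v,z)$ be the
solution without control. Let $(\tilde v,\tilde z)$ be the solution with the
same datum, the same $g$, and the control
\[
H=\beta\,\mathbf 1_{[0,t_1]}(t)\,h(x),\qquad\beta=\lambda^{r+1}.
\]

\smallskip
\textbf{Claim.} \emph{On $\Omega_\lambda$, the two solutions are not both quiet.}
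\smallskip

The claim implies the proposition. Indeed, in the original variables,
\[
\|H\|_{L^2_tH^r_x}^2\le\lambda^2\cdot\beta^2\lambda^{-4}\cdot\lambda^{2-2r}=\lambda^2 .
\]
By the Cameron--Martin theorem, the laws of the two driving paths differ by at
most $C\lambda$ in total variation. If $q$ is the probability that the first
solution is quiet, the claim gives $2q-1-C\lambda\le\P(\Omega_\lambda^c)$. Hence
$q\le2/3$ for small $\lambda$.

To prove the claim, suppose that both solutions are quiet. Put
\[
f=\tilde z-z,\quad w=\tilde v-v,\quad\xi=\Pi(z)f,\quad
\epsilon=\delta+\tilde\delta,\quad\NN_0=\|f\|_{H^1}+\|w\|,
\]
and write $Q=Q_z$ and $\J=\J_z$.

\medskip
\emph{Step 1: the effect of the control.}
Subtracting the equations, we get
\begin{equation}\label{diff}
(\partial_t-\Delta)f=\tilde F+r_1,\qquad(\partial_t-\Delta)w=\mathscr P\div r_2,
\qquad|r_i|\le C(|f|+|\nabla f|+|w|).
\end{equation}
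On $[0,t_1]$ we have
$\|\tilde F-\beta hu_0\|_{H^1}\le C\beta(t_1+\lambda^{1/2})$ and
$\|hu_0\|_{H^2}\le C$. Duhamel's formula first gives $\NN_0(t)\le C\beta t$.
Inserting this bound back into the formula gives
\[
\|f(t_1)-\beta t_1hu_0\|_{H^1}+\|w(t_1)\|\le C\beta t_1(t_1^{1/2}+\lambda^{1/2}).
\]
Since $\|z(t_1)-u_0\|_{C^1}\le Ct_1$, the same estimate holds with $\xi$ in
place of $f$. By \eqref{Q}, at time $t_1$,
\begin{equation}\label{start}
\|w\|^2+Q(\xi)+\gamma_0\|\xi\|^2
\le\beta^2t_1^2\big(-\mu+C(\gamma_0+t_1^{1/2}+\lambda^{1/2})\big)
\le-\tfrac\mu2\beta^2t_1^2 .
\end{equation}
This fixes $\gamma_0\le1$. Later constants may depend on it.

\medskip
\emph{Step 2: the functional.}
For $t\ge t_1$, define the displacement $\eta$ by
\[
D_t\eta=w+\eta\cdot\nabla v,\qquad\eta(t_1)=0 .
\]
Then $D_t\div\eta=0$, so that $\div\eta=0$. Let $\zeta=\xi+\eta\cdot\nabla z$,
and set
\begin{equation}\label{H}
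\HH=\|w-\gamma\eta\|^2+Q(\xi)+\gamma\big(\|\nabla\eta\|^2+\|\zeta\|^2\big)
+\gamma^2\|\eta\|^2,
\end{equation}
where $\gamma(t)=\gamma_0-K_1\int_{t_1}^t\epsilon\d s$. The constant $K_1$ will
be fixed in Step 4, independently of $\kappa$. By \eqref{slow1}, for small
$\kappa$,
\begin{equation}\label{gamma}
\gamma_0/2\le\gamma\le\gamma_0,\qquad|\gamma'|\le\gamma^2\qquad\text{on }[t_1,\ell].
\end{equation}
Note that $\HH(t_1)$ is the left side of \eqref{start}.

Fix a small constant $n_0$. Let $I$ be the largest subinterval of $[t_1,\ell]$
containing $t_1$ on which $\HH<0$ and $\NN_0<n_0$. Since $f$ is uniformly
Lipschitz, $\|f\|_\infty\le C\NN_0^{1/2}$ is small on $I$. Writing $N$ locally
as a graph over its tangent space, we have $f=\xi+\mathcal G(z,\xi)$, where
$\mathcal G$ is smooth, normal to $N$ at $z$, and vanishes to second order at
$\xi=0$. As $\nabla\xi$ is bounded, the $H^j$ norms of $f$ and $\xi$ are
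comparable for $j\le2$.

Next, we show that
\begin{equation}\label{lin}
\Pi(z)(\ten_{\tilde z}-\ten_z)=-\J\xi+O(|f|^2+|\nabla f|^2).
\end{equation}
By Taylor's formula, $\ten_{\tilde z}-\ten_z=\mathcal Lf+O(|f|^2+|\nabla f|^2)$.
The standard formula for the variation of the tension is
$\Pi\mathcal L\xi=-\J\xi$. Finally, $\Pi\mathcal G=0$ gives
$\Pi\Delta\mathcal G=-2\partial_j\Pi\,\partial_j\mathcal G-(\Delta\Pi)\mathcal G$.
So $\Pi\mathcal L\mathcal G$ contains no second derivative of $\xi$, and it is
$O(|f|^2+|\nabla f|^2)$. This proves \eqref{lin}.

On $I$, the inequality $\HH<0$ gives $\|w\|^2+\|\xi\|^2\le-CQ(\xi)$. Since
$Q(\xi)<0$, we also have $\|\nabla\xi\|\le C\|\xi\|$. By \eqref{lin},
\[
\NN_0^2\le-C\langle\J\xi,\xi\rangle\le C\epsilon\NN_0+C\NN_0^{5/2}.
\]
For $n_0$ small, we conclude that
\begin{equation}\label{N0}
\NN_0\le C\epsilon\quad\text{on }I .
\end{equation}

\medskip
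\emph{Step 3: the linearized system.}
Let $\NN_1=\|\xi\|_{H^2}+\|w\|_{H^1}+\|\eta\|_{H^1}$, and denote by $\err$ any
term with $\|\err\|\le C\epsilon\NN_1$. By Ladyzhenskaya's inequality and
\eqref{N0}, the function $|f|^2+|\nabla f|^2+|w|^2$ is of this type. So are
$\tilde R_1-R_1$ and $\div(\tilde R_2-R_2)$, by \eqref{a}. For $t>t_1$ and a
suitable pressure $\pi$,
\begin{align*}
D_tf&=\ten_{\tilde z}-\ten_z-w\cdot\nabla z-w\cdot\nabla f+\tilde R_1-R_1,\\
D_tw&=\Delta w-\nabla\pi-(\nabla z)^T(\ten_{\tilde z}-\ten_z)
-(\nabla f)^T\ten_{\tilde z}-w\cdot\nabla\tilde v-\div(\tilde R_2-R_2).
\end{align*}
We now use \eqref{lin}, \eqref{slow2}, the identity
$(\nabla z)^T=(\nabla z)^T\Pi(z)$, and the bound
$\|\nabla v\|_{C^1}+\|\nabla\tilde v\|_\infty+\|\ten_{\tilde z}\|_\infty\le C\epsilon$.
On $I$, they give
\begin{equation}\label{system}
\begin{gathered}
D_t\xi=-\J\xi-w\cdot\nabla z+\err,\qquad
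D_tw=\Delta w-\nabla\pi+(\nabla z)^T\J\xi+\err,\\
D_t\zeta=-\J\xi+\err,\qquad D_t\eta=w+\err,\qquad D_t\nabla\eta=\nabla w+\err .
\end{gathered}
\end{equation}

\medskip
\emph{Step 4: exponential growth.}
Put $p=w-\gamma\eta$. The computation in Appendix \ref{app} shows that
\begin{multline}\label{dH}
\tfrac12\HH'=\gamma\HH-\|\J\xi+\gamma\zeta\|^2-\|\nabla p\|^2-2\gamma\|p\|^2\\
+\tfrac12\gamma'\big(\|\nabla\eta\|^2+\|\zeta\|^2+2\gamma\|\eta\|^2
-2\langle\eta,p\rangle\big)+O(\epsilon\NN_1^2),
\end{multline}
with an implied constant independent of $K_1$. Let
\[
A_1=\|\J\xi+\gamma\zeta\|^2+\|\nabla p\|^2+\gamma\|p\|^2,\qquad
A_2=\|\nabla\eta\|^2+\|\zeta\|^2+\gamma\|\eta\|^2 .
\]
Since $2|\langle\eta,p\rangle|\le\gamma\|\eta\|^2+\gamma^{-1}\|p\|^2$, it
follows from \eqref{gamma} that
\[
\tfrac12\HH'\le\gamma\HH-A_1-\tfrac12|\gamma'|A_2+C\epsilon\NN_1^2
\le\gamma\HH-\tfrac12K_1\epsilon(A_1+A_2)+C\epsilon\NN_1^2 .
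\]
The sum $A_1+A_2$ controls $\|\eta\|_{H^1}^2$, $\|w\|_{H^1}^2$, $\|\xi\|^2$ and
$\|\J\xi\|^2$. By ellipticity of $\J$, it controls $\NN_1^2$. So we can fix
$K_1$ such that $\HH'\le2\gamma\HH$ on $I$. With \eqref{start}, this gives
\[
\tfrac\mu2\beta^2t_1^2e^{\gamma_0(t-t_1)}\le-\HH(t)\le-Q(\xi(t))\le C\NN_0(t)^2,
\qquad t\in I .
\]
Thus $\HH$ stays away from $0$ on $I$. By \eqref{N0} and \eqref{slow1}, also
$\NN_0\le n_0/2$ on $I$ when $\kappa$ is small. By continuity, $I=[t_1,\ell]$.
At $t=\ell$ the right side above is bounded, whereas
$\beta^2e^{\gamma_0\ell}=\lambda^{-1}$. This is impossible for small $\lambda$.
The claim, and hence the proposition, is proved.\qed

\section{A priori estimates}\label{sec:apriori}

\subsection{Cycles}
We return to the original variables. Fix a large $m_0$. To a datum $y$ we attach
a stopping time $S\le1$, the end of the \emph{cycle} starting at $y$.
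\begin{itemize}
\item If $m(y)<m_0$, let $S=1\wedge\inf\{t:m(t)\ge2m_0\}$.
\item If $m(y)=1/\lambda\ge m_0$, stop as soon as $m$ reaches $4/\lambda$. Stop
also at time $t_*\lambda^2$ if $m\le1/(2\lambda)$ at that time. Otherwise stop
at time $(t_*+\ell)\lambda^2$.
\end{itemize}
Here $t_*$ and $C_0$ are chosen, by Lemma \ref{lem:local} and \eqref{a}, so that
the following holds at scale $\lambda$ on the event
$\Omega'=\{\theta(t_*\lambda^2)\le1\}$:
\[
m\le2\ \text{ on }[0,t_*],\qquad\|(v,\nabla u)(t_*)\|_{C^4}\le C_0 .
\]
The constants $K$, $\kappa$ and $\ell=K\log m(y)$ are those of Proposition
\ref{prop:escape} for this $C_0$.

\begin{lemma}\label{lem:cycle}
Let $\Phi$ be a continuous nondecreasing function, constant on $[0,m_0/2]$ and
concave in $\log m$ on $[m_0/2,\infty)$. Put $\varpi(m)=\Phi(4m)-\Phi(m)$, and
assume that $\varpi(m)\le\kappa/(6K\log m)$ for $m\ge m_0$. Then, for all
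$y\in\X$,
\begin{equation}\label{cycle}
\tfrac14\varpi(m(y))\mathbf 1_{m(y)\ge m_0}+\E\,\Phi(m(S))-\Phi(m(y))
\le\E\Big[1\wedge\int_0^S\D\d t\Big]+C\,\E S,
\end{equation}
where $C$ depends on $\Phi$ and $m_0$, but not on $y$.
\end{lemma}

\begin{proof}
If $m(y)<m_0$, the left side is bounded above, and $\E S\ge c>0$ by Lemma
\ref{lem:local}(a) and \eqref{theta}.

Let $m(y)=1/\lambda\ge m_0$, and write $\varpi=\varpi(1/\lambda)$. Let $q$ be
the probability of the event $\Omega'\cap\{m(t_*\lambda^2)\le1/(2\lambda)\}$. On
this event, $\Phi$ decreases by at least $\varpi/2$, by concavity. In all cases
it increases by at most $\varpi$. On the rest of $\Omega'$, the state at time
$t_*\lambda^2$ satisfies \eqref{datum}. By the Markov property and Proposition
\ref{prop:escape},
\[
\E\Big[1\wedge\int_0^S\D\d t\Big]\ge\frac{\kappa}{3\ell}\big(\P(\Omega')-q\big)
\ge2\varpi(1-q-C\lambda^2).
\]
It remains to note that $2(1-q-C\lambda^2)+q/2-(1-q)\ge1/4$ when $m_0$ is large.
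\end{proof}

Let $0=S_0<S_1<\dots$ be the ends of successive cycles. They all precede $\tau$,
since $m$ is bounded during each cycle. Each cycle either doubles $m$ and ends
above $2m_0$, or lasts at least $t_*(m(S_k)\vee m_0)^{-2}$. Since $m$ is
continuous on $[0,\tau)$, we have $S_k\uparrow\tau$.

\subsection{Global existence}
Take $\Phi(m)=\frac\kappa{12K}\log\log(m\vee\frac{m_0}2)$, which is admissible
in Lemma \ref{lem:cycle}. Let $J$ be the first index $k$ such that $S_k\ge T$ or
$m(S_k)\ge\Lambda$. It is finite by Lemma \ref{lem:local}. We apply
\eqref{cycle} conditionally at each time $S_k$ and sum over $k<J$. By Fatou's
lemma and \eqref{diss},
\[
\E\,\Phi(m(S_J))\le\Phi(m(y))+2E(y)+C(T+1).
\]
On $\{\tau\le T\}$ we have $m(S_J)\ge\Lambda$. Letting $\Lambda\to\infty$, we
find that $\tau=\infty$ almost surely.

\subsection{Proof of Theorem \ref{thm:coer}}
Now take $\Phi(m)=-(m\vee\frac{m_0}2)^{-(2-p)/2}$. This function is bounded, and
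it is admissible if $m_0=m_0(p)$ is large. For a cycle starting at
$m=1/\lambda\ge m_0$,
\[
\int_0^Sm^p\d t\le(t_*+\ell)\lambda^2(4/\lambda)^p\le C\varpi(1/\lambda).
\]
For the other cycles, $\int_0^Sm^p\d t\le CS$. We sum \eqref{cycle} over the
indices $k$ such that $S_k<\sigma$. The increments of $\Phi$ telescope to a
bounded quantity. Only the last of these cycles extends beyond $\sigma$, and
both its length and its truncated dissipation are at most $1$. This gives
\eqref{coer}.\qed

\subsection{A Lyapunov function}

\begin{proposition}\label{prop:lyap}
There are $\alpha,c,C>0$ such that
$P_te^{\alpha E}\le Ce^{-ct}e^{\alpha E}+C$ on $\X$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Write $\mathcal I_t=\int_0^t\D\d s$. We first show that $\mathcal I_1\to\infty$
in probability as $E(y)\to\infty$. Fix $L>0$, and let
$\sigma=1\wedge\inf\{t:\mathcal I_t\ge L\}$. By \eqref{energy} and Doob's
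inequality, $\E\sup_{t\le\sigma}|E(t)-E(y)|\le C_L$. By \eqref{coer},
$\E\int_0^\sigma m\d t\le C_L$. If $\mathcal I_1<L$ and $E\ge E(y)/2$ on
$[0,\sigma]$, then $\sigma=1$ and $\int_0^\sigma m\d t\ge E(y)^{1/2}$. Therefore
\[
\P(\mathcal I_1<L)\le2C_LE(y)^{-1}+C_LE(y)^{-1/2}.
\]

Next, let $\alpha=1/(4c_0)$. By \eqref{energy},
\[
2\alpha\big(E(t)-E(y)\big)+\tfrac\alpha2\mathcal I_t
\le2\alpha c_0t+2\alpha M_t-2\alpha^2\langle M\rangle_t .
\]
The exponential of the last two terms is a supermartingale. The Cauchy--Schwarz
inequality then gives
\[
\E\,e^{\alpha(E(t)-E(y))}\le e^{\alpha c_0t}\big(\E\,e^{-\alpha\mathcal I_t/2}\big)^{1/2}.
\]
The right side is bounded for $t\le1$. For $t=1$ it is at most $1/2$ when $E(y)$
is large. Hence $P_1e^{\alpha E}\le\frac12e^{\alpha E}+C$, and we conclude by
iteration.
\end{proof}

\section{Convergence to equilibrium}\label{sec:mixing}

Fix a homotopy class $\cl$. Let $\mathbb H^s$ be the space of divergence-free
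fields of zero mean in $H^s(\T^2;\R^2)$, and put
$\|w\|_{-1}=\|(-\Delta)^{-1/2}w\|$.

\subsection{Inverting the elastic force}
For a smooth map $u_*$ and a field $\xi$ tangent along it, the linearized
elastic force is
\[
\mathcal B\xi=-\mathscr P\div(\nabla\xi\odot\nabla u_*+\nabla u_*\odot\nabla\xi).
\]

\begin{lemma}\label{lem:inverse}
There are a smooth map $u_*\in\cl$ and a linear operator $\mathcal S$ such that
$\mathcal B\mathcal S=\mathrm{id}$, and $\mathcal S$ is bounded from
$\mathbb H^s$ to $H^{s+2}(u_*^*TN)$ for every $s$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of $u_*$.}
The class $\cl$ contains an immersion $u_*$. If $\dim N\ge4$, this is Whitney's
theorem. If $\dim N=3$, then $\T^2$ and $N$ are parallelizable, so every map is
covered by an injective bundle map $T\T^2\to TN$. By Hirsch's theorem \cite{Hi},
such a map is homotopic to an immersion.

Near $x=0$, let $\mathbf n$ be a unit field tangent to $N$ and normal to the
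immersion. With $\bar\partial=\frac12(\partial_1+i\partial_2)$, set
$\Gamma=\mathbf n\cdot\bar\partial^2u_*\in\mathbb C$. We may assume that
$\Gamma$ has winding number $-1$ on a small circle around $0$. Indeed, push
$u_*$ in the direction $\mathbf n$ by a real polynomial $P$ vanishing to second
order at $0$. If $P$ is cut off in a small enough disc, the change is small in
$C^1$, and $u_*$ remains an immersion in $\cl$. A quadratic $P$ changes
$\Gamma(0)$ by $\bar\partial^2P$, so we can first arrange that $\Gamma(0)=0$.
The choice $P=L\operatorname{Re}(x_1+ix_2)^3$ then changes $\Gamma$ by
$3L(x_1-ix_2)+O(|x|^2)$, and we take $L$ large.

\emph{Step 2: the adjoint is injective.}
For a function $\chi$, let $\phi=\nabla^\perp\chi$ and
$\Sigma_{ij}=\partial_i\phi^j+\partial_j\phi^i$. Integration by parts gives
$\langle\mathcal B\xi,\phi\rangle=\langle\xi,\mathcal A\chi\rangle$, where
\[
\mathcal A\chi=-\Delta\phi^i\,\partial_iu_*-\Sigma_{ij}\,\Pi(u_*)\partial_{ij}u_* .
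\]
This operator has order three. Its symbol is injective, because $u_*$ is an
immersion. So $\mathcal A^*\mathcal A$ is a scalar, self-adjoint elliptic
operator of order six.

Suppose that $\mathcal A\chi=0$. Then $\chi$ is smooth. Let
$\Sigma=\Sigma_{11}+i\Sigma_{12}=2\bar\partial(\phi^1+i\phi^2)$. The equation
gives $|\Delta\phi|\le C|\Sigma|$, that is,
$|\bar\partial\bar\Sigma|\le C|\bar\Sigma|$. By the similarity principle
\cite{Ve}, either $\Sigma\equiv0$, or the zeros of $\bar\Sigma$ are isolated and
have positive index. The indices of the zeros of a function $\T^2\to\mathbb C$
add up to zero, so in the second case $\Sigma$ has no zeros. But the component
of the equation along $\mathbf n$ reads
$\operatorname{Re}(\bar\Sigma\,\Gamma)=0$. Then $\Sigma$ has winding number $-1$
on the small circle, and must vanish inside it. Hence $\Sigma\equiv0$. It
follows that $\phi=0$, and that $\chi$ is constant.

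\emph{Step 3: conclusion.}
The operator $\mathcal A^*\mathcal A$ is thus invertible on distributions of
zero mean. Put
$\mathcal S=\mathcal A(\mathcal A^*\mathcal A)^{-1}(\nabla^\perp)^*$, which has
order $-2$. Since $(\nabla^\perp)^*\mathcal B=\mathcal A^*$, we have
$(\nabla^\perp)^*\mathcal B\mathcal S=(\nabla^\perp)^*$. As $(\nabla^\perp)^*$
is injective on $\mathbb H^s$, the lemma follows.
\end{proof}

\subsection{Coupling in finite time}\label{sec:coupling}

\begin{proposition}\label{prop:couple}
There are $t_2>0$ and an open neighbourhood $\OO\subset\X_\cl$ of $(0,u_*)$ such
that $\|P_{t_2}(y,\cdot)-P_{t_2}(\tilde y,\cdot)\|_\TV\le\frac12$ for all
$y,\tilde y\in\OO$.
\end{proposition}

\begin{proof}
Let $(v,z)$ start from $y$ without control. Let $(\tilde v,\tilde z)$ start from
$\tilde y$, with the same $g$ and a control $H$ defined below. The control is
switched off for good at the first time $\sigma$ at which $\theta>\varepsilon$
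or $\|H\|_{H^r}>1$. Here $\varepsilon$ is a small constant depending on $u_*$.
By Lemma \ref{lem:local}(a), if $t_2$ and $\OO$ are small, both solutions stay
within $\varepsilon$ of $(0,u_*)$ in $C^0\times C^1$ up to time
$\sigma\wedge t_2$. We work on this time interval.

\emph{Step 1: the equations.}
Put $w=\tilde v-v$, $f=\tilde z-z$ and $\xi=\Pi(u_*)f$. Near $u_*(x)$, the
manifold $N$ is a graph over its tangent space, with vanishing differential at
the origin. Hence $\|f-\xi\|_{H^1}\le C\varepsilon\|\xi\|_{H^1}$. Subtracting
the equations \eqref{PDE}, we get
\[
\partial_tw=\Delta w+\mathcal B\xi+e_1,\qquad\partial_t\xi=\Delta\xi+Hu_*+e_2,
\]
where
\[
\|e_1\|_{-1}\le C\varepsilon(\|\xi\|_{H^1}+\|w\|),\qquad
\|e_2\|\le C(\|\xi\|_{H^1}+\|w\|+\varepsilon\|H\|).
\]

\emph{Step 2: decay at a prescribed rate.}
Let $\mathsf P_k$ be the spectral projection of $-\Delta$ on $[0,k^2]$. Let
$X^*(x)$ be the adjoint of the map $\g\ni B\mapsto Bu_*(x)$. For a large $k$,
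set
\[
\rho=\xi+k^2\mathcal S\mathsf P_kw,\qquad H=-k^{10}\,\mathsf P_{k^5}(X^*\rho).
\]
This feedback is a bounded linear function of $(w,f)$ with values in a
finite-dimensional space of smooth functions. So the local theory applies to the
controlled system, and the control is adapted.

We have $\mathcal B\xi=\mathcal B\rho-k^2\mathsf P_kw$ and
$\|\xi\|_{H^1}\le\|\rho\|_{H^1}+Ck^2\|w\|_{-1}$. Since
$\frac12\|w\|^2+k^2\|\mathsf P_kw\|_{-1}^2\ge\frac12k^2\|w\|_{-1}^2$, we obtain
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|w\|_{-1}^2
\le-\tfrac12\|w\|^2-\tfrac12k^2\|w\|_{-1}^2
+C\big(\|\rho\|_{H^1}+\|w\|+\varepsilon k^2\|w\|_{-1}\big)\|w\|_{-1}.
\]
The equation for $\rho$ is
\[
\partial_t\rho=\Delta\rho+Hu_*+e_2-k^2\Delta\mathcal S\mathsf P_kw
+k^2\mathcal S\mathsf P_k\partial_tw .
\]
Its last three terms are bounded in $L^2$ by
$Ck^4(\|w\|+\|\rho\|_{H^1})+C\varepsilon k^{10}\|\rho\|$. Moreover
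$\langle Hu_*,\rho\rangle=-k^{10}\|\mathsf P_{k^5}X^*\rho\|^2$. Since $\rho$ is
tangent along $u_*$ and $G$ acts transitively,
\[
k^{10}\|\rho\|^2\le Ck^{10}\|X^*\rho\|^2
\le Ck^{10}\|\mathsf P_{k^5}X^*\rho\|^2+C\|\rho\|_{H^1}^2 .
\]
Therefore
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\rho\|^2
\le-\tfrac12\|\rho\|_{H^1}^2-(c-C\varepsilon)k^{10}\|\rho\|^2
+Ck^4\big(\|w\|+\|\rho\|_{H^1}\big)\|\rho\| .
\]
We add the two estimates and use Young's inequality. For $\varepsilon$ small and
$k\ge k_0$, this gives
\begin{equation}\label{decay}
\frac{\mathrm d}{\mathrm dt}\big(\|w\|_{-1}^2+\|\rho\|^2\big)
\le-\tfrac12k^2\big(\|w\|_{-1}^2+\|\rho\|^2\big).
\end{equation}

\emph{Step 3: increasing the rate.}
Let $s_j=(1-2^{-j})t_2$ for $j\ge0$, and use $k=k_j=2^jk_0$ on $[s_j,s_{j+1})$.
Put $\Psi=\|w\|_{-1}+\|\xi\|$. By \eqref{decay}, on this interval,
\[
\Psi(t)+\|\rho(t)\|\le Ck_j^4e^{-k_j^2(t-s_j)/4}\,\Psi(s_j),\qquad
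\|H\|_{H^r}\le Ck_j^{5r+10}\|\rho\| .
\]
By induction, $\Psi(s_j)\le C\exp(Cj^2-ct_22^j)\Psi(0)$. Hence
$\|H\|_{H^r}\le C_{t_2}\Psi(0)$, uniformly in $j$. After shrinking $\OO$, this
is at most $1/2$. So the control can only be switched off because of $\theta$.
On the event $\{\theta(t_2)\le\varepsilon\}$, we get $\Psi(t)\to0$ as
$t\uparrow t_2$, and the two solutions coincide at time $t_2$.

\emph{Step 4: conclusion.}
By \eqref{theta}, this event has probability at least $1-Ct_2/\varepsilon^2$.
The second solution solves \eqref{SEL} with the driving path
$W+\int_0^\cdot H\d t$, and $\|H\|_{H^r}\le1$. By Girsanov's theorem and
Pinsker's inequality, its law at time $t_2$ is within $C\sqrt{t_2}$ of
$P_{t_2}(\tilde y,\cdot)$. It suffices to choose $t_2$ small, and then $\OO$.
\end{proof}

\subsection{Reaching the coupling region}

\begin{lemma}\label{lem:support}
Let $\bar g\in C([0,T];H^8(\T^2;G))$ with $\bar g(0)=I$. Then $\bar g$ belongs
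to the support of the law of $g$.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$, and divide $[0,T]$ at points $s_j$ into intervals
of small length $h$. Suppose that
$\|g(s_j)\bar g(s_j)^{-1}-I\|_{H^8}\le\varepsilon$. Then
$\bar g(s_{j+1})g(s_j)^{-1}=e^B$ with $\|B\|_{H^8}\le C\varepsilon$. Choose a
smooth $B'$ very close to $B$. On $[s_j,s_{j+1}]$, shift $W$ by $sB'$, where
$s=(t-s_j)/h$. The shifted process is $e^{sB'}\hat g(t)g(s_j)$, where $\hat g$
starts from $I$ and is driven by $e^{-sB'}(\circ\d W)e^{sB'}$.

Estimate \eqref{theta} holds for $\hat g$, uniformly in $B'$. So, if $h$ is
small, the following event has probability at least $1/2$ for the shifted
process: $\|g\bar g^{-1}-I\|_{H^8}$ is at most $C\varepsilon$ on the interval,
and at most $\varepsilon$ at its end. By the Cameron--Martin theorem, the same
event has positive conditional probability without the shift. We conclude by
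induction on $j$.
\end{proof}

\begin{lemma}\label{lem:access}
For every $R$ there are $T$ and $c>0$ such that $P_T(y,\OO)\ge c$ for all
$y\in\X_\cl$ with $E(y)\le R$.
\end{lemma}

\begin{proof}
We use two results of Sacks and Uhlenbeck \cite{SU}. If $\pi_2(N)\ne0$, then
some nonconstant harmonic sphere minimizes the energy in its homotopy class. If
$\pi_2(N)=0$, then every homotopy class of maps $\T^2\to N$ contains a smooth
harmonic map. The first case contradicts Assumption \ref{ass:N}, by
stereographic projection. So $\cl$ contains a harmonic map $u_\cl$.

\emph{Step 1.} For every $M$ there is $T_M$ such that $P_t(y,\OO)>0$ whenever
$y\in\X_\cl$, $m(y)\le M$ and $t\ge T_M$.

To see this, first run the equation without noise for a short time. The state
becomes smooth, with $m\le M+1$. From then on we prescribe the path $\bar u$,
and let $\bar v$ solve the two-dimensional Navier--Stokes equations with force
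$-\div(\nabla\bar u\odot\nabla\bar u)$. The path has three parts.
\begin{itemize}
\item Deform $\bar u$ to $u_\cl$ along a smooth homotopy, so quickly that
$\|\bar v\|_\infty\le M+2$.
\item Keep $\bar u=u_\cl$. The force is now a gradient, so $\|\bar v\|_\infty$
tends to $0$ at a rate depending only on $M$.
\item Deform $u_\cl$ to $u_*$, so quickly that $\bar v$ remains small.
\end{itemize}
If $t\ge T_M$, we can adjust the waiting time so that the state at time $t$ lies
in $\OO$. By transitivity, there is a piecewise smooth $H$ with
\[
H\bar u=\partial_t\bar u+\bar v\cdot\nabla\bar u-\ten_{\bar u}-b(\cdot,\bar u).
\]
Let $\partial_t\bar g=H\bar g$ and $\bar g(0)=I$. Then
$(\bar v,\bar g^{-1}\bar u)$ solves \eqref{PDE} with $g=\bar g$ and $F=0$. The
assertion follows from Lemma \ref{lem:support} and continuous dependence on $g$.

\emph{Step 2.} Let $E(y)\le R$. By \eqref{coer} and \eqref{diss}, there is a
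deterministic time $s\in[0,1]$ with $\E\,m(s)\le C_R$. We apply Markov's
inequality, and then Lemma \ref{lem:local} and \eqref{theta} on a short time
interval. This gives a time $s'\in[0,2]$ with
$P_{s'}(y,\mathcal K)\ge\frac14$, where $\mathcal K\subset\X_\cl$ is a compact
set depending only on $R$.

Let $M=\max_{\mathcal K}m$. By continuous dependence and Fatou's lemma, the
function $(t,y')\mapsto P_t(y',\OO)$ is lower semicontinuous. By Step 1, it has
a positive minimum on $[T_M,T_M+2]\times\mathcal K$. The lemma follows with
$T=T_M+2$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:mix}}
Existence and uniqueness were proved in Sections \ref{sec:local} and
\ref{sec:apriori}. The set $\X_\cl$ is invariant, because the paths are
continuous. We use the following form of Harris' theorem \cite{HMS}.

\begin{quote}
\itshape Let $(P_t)$ be a Markov semigroup on a Polish space, and let
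$\mathcal V\ge0$ satisfy $P_t\mathcal V\le Ce^{-ct}\mathcal V+C$. Suppose that
for every $R$ there are $t,\varepsilon>0$ such that
$\|P_t(y,\cdot)-P_t(\tilde y,\cdot)\|_\TV\le1-\varepsilon$ on
$\{\mathcal V\le R\}$. Then there is a unique invariant probability measure
$\nu$, and $\|P_t(y,\cdot)-\nu\|_\TV\le C'e^{-c't}(1+\mathcal V(y))$ for some
$c',C'>0$.
\end{quote}

Take $\mathcal V=e^{\alpha E}$ on $\X_\cl$. The first hypothesis is Proposition
\ref{prop:lyap}. For the second, let $E(y),E(\tilde y)\le R$. By Lemma
\ref{lem:access}, each of $P_T(y,\cdot)$ and $P_T(\tilde y,\cdot)$ dominates $c$
times a probability measure on $\OO$. Proposition \ref{prop:couple} then gives
\[
\|P_{T+t_2}(y,\cdot)-P_{T+t_2}(\tilde y,\cdot)\|_\TV\le1-c/2 .
\]
This proves the existence and uniqueness of $\nu_\cl$, and the exponential
convergence. Letting $t\to\infty$ in Proposition \ref{prop:lyap} gives
$\int e^{\alpha E}\d\nu_\cl<\infty$. Finally, by invariance, \eqref{coer} and
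\eqref{diss},
\[
\int m^p\d\nu_\cl=\int\Big(\E_y\int_0^1m^p\d t\Big)\nu_\cl(\mathrm dy)
\le C_p\int(1+E)\d\nu_\cl<\infty .
\]
The proof of Theorem \ref{thm:mix} is complete.\qed

\appendix
\section{Computation of the derivative of $\HH$}\label{app}

We derive \eqref{dH} from \eqref{system}. The sign $\simeq$ denotes equality up
to $O(\epsilon\NN_1^2)$. Since $\div v=0$, we may differentiate under the
integral with $D_t$. The commutator $[D_t,\nabla]$ has coefficients of size
$O(\epsilon)$, and $D_tV=O(\epsilon)$ by \eqref{slow2}. The main part of
$D_t\xi$ is tangent to $N$. Hence \eqref{Q} gives
\[
\tfrac12Q(\xi)'\simeq-\|\J\xi\|^2-\langle\J\xi,w\cdot\nabla z\rangle .
\]
Since $p=w-\gamma\eta$ is divergence-free, the pressure does not contribute, and
\[
\tfrac12(\|p\|^2)'\simeq-\langle\nabla w,\nabla p\rangle
+\langle\J\xi,p\cdot\nabla z\rangle-\gamma\langle w,p\rangle
-\gamma'\langle\eta,p\rangle .
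\]
Up to the same error, half the derivative of the remaining terms of \eqref{H} is
\[
\gamma\langle\nabla\eta,\nabla w\rangle-\gamma\langle\zeta,\J\xi\rangle
+\gamma^2\langle\eta,w\rangle
+\tfrac12\gamma'\big(\|\nabla\eta\|^2+\|\zeta\|^2+2\gamma\|\eta\|^2\big).
\]
The terms containing $\gamma'$ are those of \eqref{dH}. We collect the others in
three groups, using $w=p+\gamma\eta$ and $\eta\cdot\nabla z=\zeta-\xi$:
\begin{align*}
-\|\J\xi\|^2-\gamma\langle\J\xi,\zeta-\xi\rangle-\gamma\langle\zeta,\J\xi\rangle
&=\gamma\big(Q(\xi)+\gamma\|\zeta\|^2\big)-\|\J\xi+\gamma\zeta\|^2,\\
\langle\nabla w,\gamma\nabla\eta-\nabla p\rangle
&=\gamma^2\|\nabla\eta\|^2-\|\nabla p\|^2,\\
\gamma\langle w,\gamma\eta-p\rangle
&=\gamma\big(\gamma^2\|\eta\|^2+\|p\|^2\big)-2\gamma\|p\|^2 .
\end{align*}
The first terms on the right add up to $\gamma\HH$. This proves \eqref{dH}.

\end{document}
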